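\documentclass[10pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\title{Coniveau on affinoid spaces and the Hasse principle\\ far below the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\kk}{\mathbf k}
\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}
\newcommand{\bY}{\mathbf Y}
\newcommand{\HH}{\mathrm H}
\newcommand{\OO}{\mathscr O}
\newcommand{\CC}{\mathscr C}
\newcommand{\hres}{\mathscr H}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Ket}{\mathscr K_{\text{\rm\'et}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator*{\holim}{holim}
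\newcounter{nb}[section]
\newcounter{snb}[nb]
\renewcommand{\thenb}{\thesection.\arabic{nb}}
\renewcommand{\thesnb}{\thenb.\arabic{snb}}
\newcommand{\num}[1]{\par\bigskip\refstepcounter{nb}\label{#1}\noindent{\bf(\thenb)}\ }
\newcommand{\snum}[1]{\par\medskip\refstepcounter{snb}\label{#1}\noindent{\bf(\thesnb)}\ }
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\dem}{\par\medskip{\em Proof.}\ }

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

This paper compares two ways in which an \'etale cohomology class can be locally trivial: for the topology of a Berkovich space, and for the Zariski topology. Ducros \cite{Du} studied the question for curves. We treat affinoid spaces of any dimension, in positive residue characteristic, and find the exact dimension up to which the two notions agree. This dimension grows exponentially with the degree of the class. As a consequence the cohomological Hasse principle, known for two-dimensional henselian rings, holds in positive characteristic for rings of dimension $d$ in all degrees beyond roughly $\log d$.

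\head{The objects under study.} Fix distinct primes $p$ and $\ell$ and an integer $q\geq1$, and put
$$b=b(\ell,q)=1+\ell+\dots+\ell^{q-1}.$$
A pair $(R,\varpi)$, where $\varpi$ is a non-zero-divisor in a ring $R$, is {\em admissible} if $R$ is henselian along $\varpi R$, some power of $p$ lies in $\varpi R$, and $A=R[1/\varpi]$ is a filtered colimit of smooth algebras over a prime field. Such a pair has a Berkovich spectrum $X$, with completed residue fields $\hres(x)$. There are two main examples. In the first, $A$ is a smooth strictly affinoid algebra over a complete non-trivially valued field of residue characteristic $p$, and $R=A^{\circ}$. In the second, $R$ is an excellent henselian local domain of characteristic $p$, with arbitrary singularities, and $\varpi$ is a non-zero non-unit vanishing on the singular locus.

\head{Earlier results.} Let $\mathscr X$ be a smooth algebraic curve over a complete ultrametric field, and let $n$ be prime to the residue characteristic. Given the norm residue theorem, \cite[Th.~6.4]{Du} says that a class in $\HH^{q+1}(\mathscr X,\mu_n^{\otimes q})$ which is locally trivial on the analytification is Zariski-locally trivial. This is a form of the Hasse principle. Versions stated with discrete valuations are due to Kato \cite{Ka} and Saito \cite{Sa} over finite residue fields, and to Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{COP} for the Brauer group. Over an arbitrary residue field and in all degrees $\geq 2$, they were proved in equal characteristic by Harbater, Hartmann and Krashen \cite{HHK} for curves over complete discrete valuation rings, and by Hu \cite{Hu} for henselian local rings. This answered a question of Colliot-Th\'el\`ene.

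All these results concern schemes of dimension two. In higher dimension, Kerz and Saito \cite{KS} proved the prime-to-$p$ part of Kato's conjectures, which deal with the top degree over finite residue fields. Kerz, Esnault and Wittenberg \cite{KEW} studied restriction to the special fibre in weight equal to the relative dimension. We know of no earlier Hasse principle for singular rings in a degree smaller than the dimension.

\subsection*{The results}

\noindent{\bf Theorem~\ref{main}.} {\em Let $(R,\varpi)$ be an admissible pair whose spectrum $X$ has covering dimension at most $b$. A class in $\HH^{q+1}(A,\mu_\ell^{\otimes q})$ which vanishes over $\hres(x)$ for every $x\in X$ is Zariski-locally trivial on $\Spec A$.}

\medskip
This applies to every smooth strictly affinoid space of dimension at most $b$, for instance over $\QQ_p$ or $\mathbb C_p$.

\head{Theorem~\ref{hasse}.} {\em Let $R$ be an excellent domain of characteristic $p$, henselian along a non-zero ideal, with fraction field $F$. Let $n$ be prime to $p$, and assume that $\dim R\leq 1+b(\ell,q)$ for every prime $\ell$ dividing $n$. Then
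$$\HH^{q+1}(F,\mu_n^{\otimes q})\longrightarrow\prod_v\HH^{q+1}(F_v,\mu_n^{\otimes q})$$
is injective, where $v$ runs through the discrete valuations of $F$ that are non-negative on $R$.}

\head{Comments.} Nothing is assumed about the residue fields or the singularities of $R$. The hypothesis holds for all $n$ prime to $p$ when $\dim R\leq2^q$. So the principle holds in every degree $\geq3$ up to dimension $4$, and in every degree $\geq11$ up to dimension $1024$. In any dimension $d$, it holds in every degree $\geq3$ when all prime factors of $n$ are at least $d-2$. For $q=1$ the bound is the classical one, $\dim R\leq2$.

\head{Optimality.} Both bounds are exact, for all $p$, $\ell$ and $q$. Theorem~\ref{sharp} gives a smooth affinoid space of dimension $b+1$, and an excellent henselian local domain of dimension $b+2$, for which the conclusions fail. The classes live on the product of a Tate curve with an affine variety, and have the same shape as those of \cite[\S7]{Du}.

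\subsection*{The method}

\noindent{\bf Where $b$ comes from.} A Zariski-locally trivial class on a smooth scheme lifts to motivic cohomology in bidegree $(q+1,q)$. The product of the first $q$ Milnor operations takes it to bidegree $(2b+1,b)$, where smooth schemes have no cohomology. On a Berkovich space of dimension greater than $b$, the corresponding group need not vanish. This operation and the number $b$ are those of Voevodsky's proof of the norm residue theorem \cite{V2}. The use of such operations as obstructions goes back to Atiyah and Hirzebruch \cite{AH}; see \cite{BO} for coniveau. Our task is to show that no obstruction occurs in lower dimension.

\head{A smooth splitting scheme.} Let $\alpha$ be locally trivial on $X$. In Section~\ref{UNI} we lift $\alpha$ over $X$ to the algebraic cobordism spectrum of an explicit smooth variety. This step uses the bound $b$ on the dimension. Its ideas come from Margolis's splitting theorem \cite{Ma} and from the Conner--Floyd conjecture \cite{RW}. Cobordism, unlike motivic cohomology, is described by smooth Hilbert schemes \cite{E2}. In Section~\ref{SPL} this gives a smooth $A$-scheme on which $\alpha$ is Zariski-locally trivial, with local sections over $X$ that agree up to coherent polynomial homotopy.

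\head{An Oka principle.} In Section~\ref{DISC} we glue these local sections. Analytic partitions of unity do not exist on $X$, but approximate ones exist on a tower of disc bundles over $X$, built from Jouanolou's affine bundle over $\PP^1$.

\head{Descent.} In Section~\ref{DESC} we come down the tower. Each step is a relative curve, and we follow the idea at the centre of Ducros's proof: the class is a sum of corestrictions of multiples of first Chern classes, and formal line bundles on a proper scheme are algebraic. We can produce these formal line bundles only after multiplying by a power of $p$. For this reason we do not treat residue characteristic zero, and we prove Theorem~\ref{hasse} only in equal characteristic.

\subsection*{Conventions}

\begin{itemize}
\item When no coefficients are shown, $\HH^i$ is \'etale cohomology with coefficients in $\mu_\ell^{\otimes q}$. Motivic cohomology with coefficients in $\ZZ/\ell$ is written $\HH^{i,j}$.

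\item We write $\kk$ for $\QQ$ or $\FF_p$. A ring is {\em ind-smooth} if it is a filtered colimit of smooth $\kk$-algebras. By Popescu's theorem, regular $\kk$-algebras are ind-smooth. Functors on smooth algebras are extended to ind-smooth ones by filtered colimits.

\item Let $B$ be ind-smooth. Then $\HH^{i,j}(B)=0$ for $i>2j$. By \cite{V2}, the map $\HH^{i,q}(B)\to\HH^i(B)$ is bijective for $i\leq q$, and it identifies $\HH^{q+1,q}(B)$ with the group of Zariski-locally trivial classes. If $B$ is regular, these are the classes vanishing at the generic points \cite{CHK}.

\item Let $(R,I)$ be a henselian pair and $S$ a proper $R$-scheme. A bounded below complex of torsion sheaves has the same cohomology on $S$ and on $S\otimes R/I$, by \cite{Ga} and proper base change. We call this {\em henselian base change}.
\end{itemize}

\section{Cocycles on the Berkovich spectrum}\label{COC}

\subsection*{The spectrum and its local rings}

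\num{spec} Let $R$ be a ring, let $\varpi\in R$ and put $A=R[1/\varpi]$. The {\em spectrum} $X$ of $(R,\varpi)$ is the compact Hausdorff space of multiplicative seminorms on $A$ that are bounded by $1$ on $R$ and satisfy $|\varpi|=1/2$. If $\varpi$ is a non-zero-divisor and $a\in A$ satisfies $|a|<1$ on $X$, then a power of $a$ lies in $\varpi R$ \cite[Th.~1.3.1]{Be}. We write $\dim X$ for the covering dimension. In the affinoid case $X$ is the usual Berkovich spectrum, and $\dim X\leq\dim A$ \cite[Th.~3.2.6]{Be}.

\num{dim}{\bf Lemma.} {\em If $R$ is noetherian of dimension at most $d$, then $\dim X\leq d-1$.}

\dem Every finite open cover of $X$ is refined by the inverse image of an open cover of a compact set $\Theta=\{(|f_1(x)|,\dots,|f_m(x)|):x\in X\}\subset\mathbb R^m$, for suitable $f_i\in R$. By Abhyankar's inequality, the value group of each $x$ has rational rank at most $d$. So $\Theta$ lies in a countable union of sets of the following kind: some coordinates vanish, and the logarithms in base $2$ of the others lie in a rational affine subspace of dimension at most $d-1$. The countable sum theorem gives $\dim\Theta\leq d-1$.~$\Box$

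\num{stalk} {\em From now until the end of Section~\ref{DESC}, the pair $(R,\varpi)$ is admissible.} Note that $\ell$ is then invertible in $R$.

For $U$ open in $X$, let $\CC(U)$ be the ring of families $s=(s(x)\in\hres(x))_{x\in U}$ with the following property: for every $x\in U$ and $\eps>0$, there are $a,g\in A$ such that $g$ does not vanish and $|s-a/g|<\eps$ near $x$. The function $|s|$ is then continuous. Let $\OO(U)$ be the filtered colimit of the \'etale $A$-algebras equipped with an $A$-homomorphism to $\CC(U)$. It is ind-smooth, and it maps to $\CC(U)$.

By Newton's method, a simple root in $\hres(x)$ of a monic polynomial over $A$ extends uniquely to a root in the stalk $\CC_x$. Hence $\OO_x$ is the colimit of the \'etale $A$-algebras equipped with a map to $\hres(x)$. This is a henselian local ring, whose residue field is dense and separably closed in $\hres(x)$. Consequently $\HH^i(\OO_x)=\HH^i(\hres(x))$.

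\subsection*{Lifting cocycles}

\num{cocycle} Let $\mathscr F$ be a presheaf of spaces on $X$. A {\em cocycle} of $\mathscr F$ consists of a finite open cover $(U_i)$ and a point of $\holim_\sigma\mathscr F(U_\sigma)$. Here $\sigma$ runs through the simplices of the nerve, and $U_\sigma=\bigcap_{i\in\sigma}U_i$. Concretely, this point is a family of maps $|\sigma|\to\mathscr F(U_\sigma)$ compatible with faces. We consider cocycles up to homotopy and refinement of the cover. At each $x$ a cocycle has a {\em germ}, which is a connected component of the stalk $\mathscr F_x$. Since the limit is finite, a cocycle of a filtered colimit of presheaves comes from one of them.

A functor from ind-smooth rings to spaces is regarded as a presheaf on $X$ by evaluating it on the rings $\OO(U)$. For example, let $\Ket(B)$ be the space attached to the \'etale cohomology complex of $B$, with $\pi_i\Ket(B)=\HH^{q+1-i}(B)$. A class in $\HH^{q+1}(A)$ defines a cocycle of $\Ket$ on the trivial cover.

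\num{lift}{\bf Lemma.} {\em Assume $\dim X\leq d$. Let $\mathscr F\to\mathscr G$ be a map of presheaves of spaces, and let $\gamma$ be a cocycle of $\mathscr G$. Suppose that, for every $x$, the homotopy fibre of $\mathscr F_x\to\mathscr G_x$ over the germ of $\gamma$ is non-empty and $(d-1)$-connected. Then $\gamma$ lifts to a cocycle of $\mathscr F$.}

\dem We may assume that the map is a fibration on each open set. Let $0\leq j\leq d$, and suppose that a lift is given on the $(j-1)$-skeleton of the nerve. For a $j$-simplex $\sigma$ and a point $x\in U_\sigma$, the lift extends over $|\sigma|$ after restriction to some neighbourhood $U_{\sigma,x}$ of $x$.

Choose an open cover $(U'_i)$ with $\overline{U'_i}\subset U_i$. For each $x$, choose an index $i(x)$ and an open neighbourhood $W_x\subset U'_{i(x)}$ of $x$ with two properties: $W_x$ misses $U'_i$ whenever $x\notin U_i$, and $W_x\subset U_{\sigma,x}$ whenever $x\in U_\sigma$. Pass to a finite subcover of $(W_x)$. Suppose that $W_{x_0},\dots,W_{x_j}$ meet, and put $\sigma=\{i(x_0),\dots,i(x_j)\}$. Then $x_0\in U_\sigma$. Either $\sigma$ has dimension less than $j$, and the given lift applies, or the intersection lies in $U_{\sigma,x_0}$. In both cases the lift extends over this simplex of the new nerve.

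We thus obtain a lift on the $d$-skeleton. It remains to pass to a refinement whose nerve has dimension at most $d$.~$\Box$

\section{A universal variety}\label{UNI}

\subsection*{Review of algebraic cobordism}

\num{mgl} We work in the stable motivic homotopy category of $\kk$, and write $T=\Sigma^{2,1}$. A motivic spectrum $E$ gives a functor $\Omega^\infty E$ from ind-smooth rings to spaces. Connectivity refers to Morel's homotopy $t$-structure. If $E$ is $m$-connective and $B$ is ind-smooth, local and henselian, then the spectrum $E(B)$ is $m$-connective. Suspension spectra of smooth varieties are $0$-connective, and $\Sigma^{i,j}$ raises connectivity by $i-j$.

Put $H=H\ZZ/\ell$ and $\Lambda=\MGL_{(\ell)}$, and let $\theta:\Lambda\to H$ be the Thom class. We write $f_w$ and $s_w$ for the effective covers and the slices. We use the following facts, for which see \cite[\S\S6--8]{Ho}.

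\begin{itemize}
\item[$a)$] The ring $\pi_{2*,*}\Lambda$ is the localized Lazard ring $L=\ZZ_{(\ell)}[a_1,a_2,\dots]$, and $\Lambda^{i,j}(\kk)=0$ for $i>2j$.
\item[$b)$] We have $s_w\Lambda=T^wH\ZZ\otimes L_w$, compatibly with multiplication by $L$. The spectrum $f_w\Lambda$ is $w$-connective.
\item[$c)$] We have $H\wedge\Lambda=\bigoplus_wT^wH\otimes\FF_\ell[c_1,c_2,\dots]_w$, with $c_i$ of weight $i$. The $a_i$ can be chosen so that the Hurewicz map $L\to\FF_\ell[c_1,c_2,\dots]$ kills $a_i$ when $i+1$ is a power of $\ell$, and sends the other $a_i$ to algebraically independent elements.
\end{itemize}
We put $v_0=\ell$, and $v_j=a_{\ell^j-1}$ for $j\geq1$.

\num{Q} Let $Q$ be the stable operation dual to $\tau_0\cdots\tau_{q-1}$ in the Milnor basis of the dual motivic Steenrod algebra (\cite[\S\S12--13]{V1}, \cite{HKO}). Up to sign it is $Q_0\cdots Q_{q-1}$. Its bidegree is $(2b-q,b-q)$.

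\subsection*{The variety $\bY$}

\num{Y} Let $\bP=\prod_{j=0}^{q-1}\PP^{\ell^j}$, a variety of dimension $b$. Let $h_j$ be the hyperplane class of the $j$-th factor, so that $h=\prod h_j^{\ell^j}$ is the class of a point. Let $\mathscr L_j$ be the line bundle $\OO(\ell)$ of the $j$-th factor. Let $\bU\to\bP$ be the variety of $q$-tuples of non-zero vectors $s_j\in\mathscr L_j$. The $\ell$-th roots of $s_j$ form a $\mu_\ell$-torsor on $\bU$. Its class $u_j\in\HH^{1,1}(\bU)$ has Bockstein $\pm h_j$. We put $u=u_0\cdots u_{q-1}\in\HH^{q,q}(\bU)$.

Let $\bY\to\bP$ be the variety of tuples $(s_0,\dots,s_{q-1},y,z)$, with $s_j\in\mathscr L_j$, $y\in\bigotimes\mathscr L_j^{-1}$ and $z\in\Aff^1$, such that
$$sy=z(1-z),\qquad\text{where } s=s_0\cdots s_{q-1}.$$
Let $\bY'$ and $\bY''$ be the complements of $\{s=0,z=1\}$ and $\{s=0,z=0\}$. The coordinates $s_j$ and $z/s=y/(1-z)$ make $\bY'$ a vector bundle over $\bP$. By symmetry $\bY''$ is also one, and $\bY'\cap\bY''=\bU\times\Aff^1$. So $\bY$ is smooth, quasi-projective and covered by affine spaces, and there is a Mayer--Vietoris cofibre sequence
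$$\bU_+\longrightarrow\bP_+\vee\bP_+\longrightarrow\bY_+\xrightarrow{\ \partial\ }\Sigma\bU_+.$$
We define
$$\delta:\Lambda\wedge\bY_+\xrightarrow{\ \partial\ }\Sigma\Lambda\wedge\bU_+\xrightarrow{\ \theta u\ }\Sigma^{q+1,q}H.$$
This map vanishes on $\Lambda\wedge\bY'_+$.

\num{moore}{\bf Lemma.} {\em We have $Q(u)=\pm h$ on $\bU$, and $Q(\theta u)=\pm\theta h$ on $\Lambda\wedge\bU_+$.}

\dem The coaction of the dual Steenrod algebra is multiplicative, and sends $u_j$ to $u_j\otimes1\pm\sum_ih_j^{\ell^i}\otimes\tau_i$. The square $\tau_i^2$ is zero for odd $\ell$. For $\ell=2$ it is a combination of Milnor monomials containing at most one of the $\tau_k$. So the coefficient of $\tau_0\cdots\tau_{q-1}$ in the coaction on $u$ is $\sum_w\pm\prod_jh_j^{\ell^{w(j)}}$, where $w$ runs through the permutations of $\{0,\dots,q-1\}$. Since $h_j^{\ell^j+1}=0$, only the identity contributes. The coaction on $\theta$ involves only the $\xi_i$, which gives the second formula.~$\Box$

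\subsection*{A Koszul module}

\num{K} Let $K=\Lambda/v_0\wedge_\Lambda\dots\wedge_\Lambda\Lambda/v_{q-1}$ and $I=(v_0,\dots,v_{q-1})\subset L$. By (\ref{mgl}) we have $s_wK=T^wH\otimes(L/I)_w$, the spectrum $f_wK$ is $w$-connective, and $\pi_{2*,*}\Lambda\to\pi_{2*,*}K$ is onto. Let $\iota:K\to s_0K=H$ be the canonical map. It extends $\theta$, and it generates the group $[K,H]=[H,H]=\FF_\ell$. Put $m=\ell^q-1$, so that $m\geq b$, and put $\overline K=K/f_mK$.

\num{section}{\bf Lemma.} {\em The map $\overline K\to H$ induced by $\iota$ has a section, as a map of spectra.}

\dem The $v_j$ vanish in the $\Lambda$-algebra $H\wedge\Lambda$, so its unit extends to a $\Lambda$-linear map $K\to H\wedge\Lambda$. For $w<m$, the map $(L/I)_w\to\FF_\ell[c_1,c_2,\dots]_w$ is injective by (\ref{mgl})\,$c)$. Choosing retractions, we get a map
$$K\longrightarrow\bigoplus_{0\leq w<m}T^wH\otimes(L/I)_w.$$
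It factors through $\overline K$, because $f_m$ kills the target. On the $w$-th slice it is given by a matrix over $\FF_\ell$. This matrix is the identity, as one sees on $\pi_{2w,w}$. So $\overline K$ is isomorphic to the target, and the summand $w=0$ gives the section.~$\Box$

\num{N}{\bf Proposition.} {\em There are a $1$-connective spectrum $N$ and maps $N\to\Lambda\wedge\bY_+$ and $N\to\Sigma^{q+1,q}\overline K$ such that:
\begin{itemize}
\item[$i)$] the fibre of the second map is $b$-connective;
\item[$ii)$] the two maps $N\to\Sigma^{q+1,q}H$ obtained by composing with $\delta$ and with $\iota$ agree up to an element of $\FF_\ell^\times$.
\end{itemize}}

\dem We proceed in three steps.

\snum{N1} The Euler classes $\ell h_j$ vanish modulo $\ell$, so $H\wedge\bU_+\to H\wedge\bP_+$ is split surjective. Choose $z\in\pi_{2b,b}(H\wedge\bU_+)$ with $\langle h,z\rangle=1$. The spectrum $\Sigma f_mK\wedge\bU_+$ is $(b+1)$-connective, so its $\pi_{2b,b}$ vanishes. By Lemma~\ref{section}, the class $z$ therefore lifts to $\widetilde z\in\pi_{2b,b}(K\wedge\bU_+)$.

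The module $\Lambda\wedge\bP_+$ is a finite sum of modules $T^w\Lambda$. So, by (\ref{K}), the image of $\widetilde z$ in $\pi_{2b,b}(K\wedge\bP_+)$ comes from a $\Lambda$-linear map $\zeta:T^b\Lambda\to\Lambda\wedge\bP_+$. Since $\langle h,z\rangle=1$, we have $\theta h\circ\zeta=T^b\theta$.

\snum{N2} Let $K^\vee$ be the $\Lambda$-linear dual of $K$, and let $e:T^bK^\vee\to T^b\Lambda$ be induced by the unit of $K$. The dual of $\Lambda/v_j$ is $\Sigma^{-1}T^{1-\ell^j}\Lambda/v_j$. Hence
$$T^bK^\vee\simeq\Sigma^{q,q}K.$$
By duality, $\widetilde z$ is a map $\varphi:T^bK^\vee\to\Lambda\wedge\bU_+$, whose composite with the projection to $\Lambda\wedge\bP_+$ is $\zeta\circ e$.

The map $\theta u\circ\varphi:\Sigma^{q,q}K\to\Sigma^{q,q}H$ equals $\lambda\iota$ for some $\lambda\in\FF_\ell$. We claim that $\lambda\neq0$. By Lemma~\ref{moore},
$$Q(\theta u\circ\varphi)=\pm\,\theta h\circ\zeta\circ e=\pm\,T^b\theta\circ e.$$
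The $v_j$ vanish in $H\wedge\Lambda$, so $H\wedge e$ is split surjective. Therefore $e^*$ is injective on motivic cohomology, and $T^b\theta\circ e\neq0$. This proves the claim.

\snum{N3} Let $N$ be the cofibre of $e$. It sits in a cofibre sequence
$$T^b\Lambda\longrightarrow N\longrightarrow\Sigma^{q+1,q}K.$$
So $N$ is $1$-connective, and $i)$ holds because $T^b\Lambda$ and $\Sigma^{q+1,q}f_mK$ are $b$-connective. The maps $\varphi$ and $\zeta$ extend to a morphism from the cofibre sequence of $e$ to the Mayer--Vietoris sequence of (\ref{Y}) smashed with $\Lambda$. This gives $N\to\Lambda\wedge\bY_+$, and $ii)$ holds with the unit $\lambda$.~$\Box$

\num{cob}{\bf Corollary.} {\em Assume $\dim X\leq b$, and let $\alpha\in\HH^{q+1}(A)$ vanish over every $\hres(x)$. There is a cocycle of $\Omega^\infty(\MGL\wedge\bY_+)$, with trivial germs, whose image in $\Ket$ under $\delta$ is a multiple of $\alpha$ by an integer prime to $\ell$.}

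\dem On each stalk, $\Omega^\infty\Sigma^{q+1,q}H\to\Ket$ is the inclusion of the neutral component. By (\ref{stalk}) and Lemma~\ref{lift}, the class $\alpha$ lifts to a cocycle of $\Omega^\infty\Sigma^{q+1,q}H$. Send this cocycle to $\Omega^\infty\Sigma^{q+1,q}\overline K$ by Lemma~\ref{section}. Lift the result to $\Omega^\infty N$ by Lemma~\ref{lift} and Proposition~\ref{N}, and map it to $\Omega^\infty(\Lambda\wedge\bY_+)$. Its germs are trivial, because $N$ is $1$-connective. A prime-to-$\ell$ multiple comes from $\MGL\wedge\bY_+$. By compactness of $X$, a further such multiple has trivial germs there.~$\Box$

\section{Smooth splitting schemes}\label{SPL}

\subsection*{Finite syntomic schemes}

\num{fsyn} For a functor $\mathscr F$ on rings, let $\Sing\mathscr F(B)$ be the realization of $\mathscr F(B[\Delta^\bullet])$, where $\Delta^\bullet$ is the cosimplicial algebraic simplex. Apply this to the groupoid of finite syntomic $B$-schemes equipped with a morphism to $\bY$, and call the result $M(B)$. It is an $E_\infty$-monoid under disjoint union. By \cite[\S\S3.3--3.4]{E2} and \cite[Th.~3.4.11]{E1}, there is a map
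$$M(B)^{\rm gp}\longrightarrow\Omega^\infty(\MGL\wedge\bY_+)(B),$$
natural in $B$ and in the smooth variety $\bY$, which is an equivalence when $B$ is ind-smooth, local and henselian.

We need to remove the group completion, and do so by a variant of the argument of \cite{BE}. Fix a point $o\in\bY'(\kk)$. Let $M_n\subset M$ be the part of degree $n$, and let $M_\infty$ be the colimit of the $M_n$ under addition of $o$. Let $\Pi$ be a finite acyclic complex whose fundamental group surjects onto the alternating group $\mathfrak A_5$, for instance the Poincar\'e sphere minus an open ball. Permuting five copies of $o$ gives a map $\Pi\to M_5(\kk)$. Since $\Pi$ is acyclic, the map $M_\infty\to M^{\rm gp}$ extends to the mapping cone $M_\infty\cup C\Pi$.

\num{plus}{\bf Lemma.} {\em Let $B$ be a henselian local $\kk$-algebra. Then $M_\infty(B)\cup C\Pi\to M(B)^{\rm gp}$ has contractible homotopy fibre over the neutral component.}

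\dem We first show that inverting $o$ makes $\pi_0M(B)$ a group. It suffices to prove that a connected, hence local, finite syntomic scheme $W\to\bY$ is a summand of a multiple of $o$. The scheme $W$ maps into one of the affine spaces covering $\bY$, and these charts are linked through $\kk$-points. So we may assume that the map is constant with value $o$.

Embed $W$ in $\Aff^r_B$, with ideal $J$, and choose $f_1,\dots,f_r\in J$ giving a basis of $J/J^2$. The ideal $J^2$ contains monic polynomials in $x_i$ of every large degree. So we can arrange that $f_i$ is $x_i^n$ plus terms of lower total degree. Then $W$ is open and closed in the finite syntomic scheme $V(f_1,\dots,f_r)$. Scaling the lower terms deforms this scheme to $V(x_1^n,\dots,x_r^n)$. The homotopies $x^{k-1}(x-t)$ then deform it to $n^r$ points, as required.

By the group completion theorem (see \cite[\S3]{BE}), the map from $M_\infty(B)$ to the degree zero part of $M(B)^{\rm gp}$ is acyclic. The map $M_\infty(B)\to M_\infty(B)\cup C\Pi$ is also acyclic. It therefore suffices to show that the neutral component of this mapping cone has abelian fundamental group. Attaching the cone kills the image of every $\mathfrak A_n$. Any two loops come from $M_n(B)$ for some even $n$. In $M_{2n}(B)$, conjugate one of them by the even permutation exchanging the two blocks of $n$ points. It then commutes with the other.~$\Box$

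\medskip
The next lemma lets us realize the cone inside a smooth variety.

\num{attach}{\bf Lemma.} {\em Let $V$ be a smooth affine $\kk$-variety and $E\subset V$ a closed subscheme. Let $\eta\in\HH^{i,j}(V)$ vanish on a neighbourhood of $E$. There is a morphism from $V$ to a smooth affine variety $V'$ such that $\eta$ comes from $\HH^{i,j}(V')$, and such that $E\to V'$ is joined to a constant map by a homotopy $E\times\Aff^1\to V'$.}

\dem Lift $\eta$ to a class with support in a closed subscheme $Z$ disjoint from $E$. Embed $V$ in $\Aff^n\times\{0\}\subset\Aff^{n+1}$. Let $S$ be the union of $V$ and the schematic image of the map $E\times\Aff^1\to\Aff^{n+1}$ given by $(a,t)\mapsto((1-t)a,t)$. Near $Z$, the scheme $S$ coincides with $V$. Let $S^h$ be the henselization of $\Aff^{n+1}$ along $S$.

Choose an affine \'etale neighbourhood $W\to\Aff^{n+1}$ of $V$ with a retraction $r:W\to V$ \cite{El}, and put $W^h=W\times_{\Aff^{n+1}}S^h$. The inverse image of $Z$ in $W^h$ under $r$ is quasi-finite over $S^h$. Its fibre over $S$ contains $Z$ as an open and closed subscheme. By Zariski's main theorem and the lifting of idempotents, this inverse image has an open and closed subscheme $Z'$ which is finite over $S^h$ and has fibre $Z$ over $S$. By Nakayama's lemma, $Z'\to S^h$ is a closed immersion.

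Nisnevich excision gives $\HH^{i,j}_{Z'}(W^h)=\HH^{i,j}_{Z'}(S^h)$. So the component of $r^*\eta$ along $Z'$ defines a class on $S^h$, and this class restricts to $\eta$ on $V$. It is defined on some affine \'etale neighbourhood $V'$ of $S$ in $\Aff^{n+1}$. The homotopy is the composite $E\times\Aff^1\to S\to V'$.~$\Box$

\subsection*{Polynomial cocycles}

\num{poly}{\bf Definition.} {\em For a finite set $\tau$, put $B[\Delta^\tau]=B[T_v:v\in\tau]/(\sum T_v-1)$. Let $Y$ be an affine $A$-scheme. A {\em polynomial cocycle} in $Y$ consists of a finite open cover $(W_v)$ of $X$ and, for each simplex $\tau$ of its nerve, a point $y_\tau$ of the $A$-scheme $Y$ with values in $\CC(W_\tau)[\Delta^\tau]$. These points must be compatible with faces.}

\num{split}{\bf Proposition.} {\em Assume $\dim X\leq b$, and let $\alpha\in\HH^{q+1}(A)$ vanish over every $\hres(x)$. There is a smooth affine $A$-scheme which admits a polynomial cocycle, and on which $\alpha$ is Zariski-locally trivial.}

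\dem We may multiply $\alpha$ by an integer prime to $\ell$.

\snum{split1} By Corollary~\ref{cob}, (\ref{fsyn}) and Lemmas~\ref{plus} and~\ref{lift}, the class $\alpha$ is the image of a cocycle of $M_n\cup C\Pi$ for some $n$. Let $G_r$ be the variety of local complete intersection subschemes of length $n$ in $\Aff^r$, equipped with a morphism to $\bY$. It is a Weil restriction of $\bY$ over the smooth Hilbert scheme of such subschemes, so it is smooth and quasi-projective. Spaces of embeddings in $\Aff^\infty$ are $\Aff^1$-contractible, so $M_n=\varinjlim_r\Sing G_r$ \cite[Lemma~3.5.1]{E2}. For large $r$, the cocycle thus comes from $\Sing G_r\cup C\Pi$. Here $\Pi$ maps into the closed subvariety where the morphism to $\bY$ is constant with value $o$.

By Jouanolou's trick, there is an affine variety $V$ which is a torsor under a vector bundle on $G_r$. Then $\Sing V\simeq\Sing G_r$. Let $E\subset V$ be the inverse image of the closed subvariety just mentioned. The universal family and $\delta$ define a class $\eta\in\HH^{q+1,q}(V)$. This class vanishes on the open subset where the morphism lands in $\bY'$, which is a neighbourhood of $E$.

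Lemma~\ref{attach} now gives $V'$, a class $\eta'$ on $V'$, and a map $\Sing V\cup C\Pi\to\Sing V'$. The two resulting maps from $\Sing V\cup C\Pi$ to $\Omega^\infty\Sigma^{q+1,q}H$ agree on $\Sing V$. They are homotopic, because $\Pi$ is acyclic. Let $\alpha'\in\HH^{q+1}(V')$ be the image of $\eta'$; it is Zariski-locally trivial. We have found a cocycle of $\Sing V'$ whose image under $\alpha'$ is $\alpha$.

\snum{split2} Let $(U_i)$ be the cover of this cocycle, and $\mathscr N$ its nerve. By simplicial approximation (Kan's functor $\mathrm{Ex}^\infty$), the cocycle is represented by compatible simplicial maps on some iterated barycentric subdivision $\mathscr N'$ of $\mathscr N$. For a simplex $\tau$ of $\mathscr N'$, let $\sigma$ be the smallest simplex of $\mathscr N$ containing it, and put $B_\tau=\OO(U_\sigma)$. Let $P\subset\prod_\tau B_\tau[\Delta^\tau]$ be the $A$-algebra of families compatible with faces. The simplicial maps amount to a morphism $y:\Spec P\to V'$.

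The ring $P$ is built one simplex at a time, by fibre products along the surjections $B_\tau[\Delta^\tau]\to B_\tau[\partial\Delta^\tau]$. \'Etale cohomology with torsion coefficients takes such Milnor squares to homotopy cartesian squares \cite{BM}. Together with homotopy invariance, this gives
$$\Ket(P)\simeq\holim_\tau\Ket(B_\tau)\simeq\holim_\sigma\Ket(\OO(U_\sigma)).$$
Under this equivalence, $y^*\alpha'$ corresponds to the image of our cocycle. Hence $y^*\alpha'=\alpha$ in $\HH^{q+1}(P)$.

\snum{split3} By a limit argument, $\Spec P\to\Spec A\times V'$ factors through a finitely presented affine scheme $Y_0$ on which $\alpha=\alpha'$. Embed $Y_0$ in an affine space over $\Spec A\times V'$. By henselian base change, the equality $\alpha=\alpha'$ holds on an affine \'etale neighbourhood $Y$ of $Y_0$. The scheme $Y$ is smooth over $A$, the class $\alpha$ is Zariski-locally trivial on it, and it has a point with values in $P$.

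Finally, choose a continuous map $X\to|\mathscr N|$ from a partition of unity subordinate to $(U_i)$. For each vertex $v$ of $\mathscr N'$, let $W_v$ be the inverse image of its open star. With $\tau$ and $\sigma$ as above, we have $W_\tau\subset U_\sigma$. So the $P$-point of $Y$ restricts to a polynomial cocycle on $(W_v)$.~$\Box$

\section{Disc bundles and partitions of unity}\label{DISC}

\num{disc} Let $f\in A$ and let $\xi$ be a variable. Let $R_{[f]}$ be the henselization along $\varpi$ of the subring
$$R[\xi,\ f\xi,\ f(1-f\xi)]\subset A[\xi].$$
The ring $A_{[f]}=R_{[f]}[1/\varpi]$ is ind-\'etale over $A[\xi]$, so the pair $(R_{[f]},\varpi)$ is admissible. We call it the {\em disc bundle} of $f$. On its spectrum, the element $t_f=f\xi$ satisfies
$$|t_f|\leq\min(1,|f|),\qquad|1-t_f|\leq\min(1,|f|^{-1}).$$
A {\em tower} over $A$ is an algebra $A'$ obtained by repeating this construction finitely many times. Its spectrum $X'$ maps to $X$, and sections of $\CC$ pull back to $X'$.

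\num{part}{\bf Lemma.} {\em Let $(U_i)$ be a finite open cover of $X$, and let $\eps>0$. There are a tower $A'$ and elements $t_i\in A'$ such that $\sum t_i=1$, $|t_i|\leq1$ on $X'$, and $|t_i|\leq\eps$ above $X-U_i$.}

\dem Let $x\in U_i$. Choose finitely many $f_j,g_k\in A$ with $|f_j(x)|>1>|g_k(x)|$, such that the conditions $|f_j|\geq1$ and $|g_k|\leq1$ together define a subset of $U_i$. By compactness there is $\rho<1$ with two properties. At each point outside $U_i$, some $|f_j|$ is at most $\rho$ or some $|g_k|$ is at least $\rho^{-1}$. On some neighbourhood $U'$ of $x$, all the $|f_j|$ are at least $\rho^{-1}$ and all the $|g_k|$ are at most $\rho$.

In the tower defined by the $f_j^n$ and the $g_k^n$, put
$$e=\prod_jt_{f_j^n}\prod_k(1-t_{g_k^n}).$$
Then $|e|\leq1$ everywhere, $|e|\leq\rho^n$ above $X-U_i$, and $|1-e|\leq\rho^n$ above $U'$.

Cover $X$ by finitely many sets $U'$ and take $n$ large. We get elements $e_1,\dots,e_r$ in one tower. The products $e_s\prod_{s'<s}(1-e_{s'})$ have sum $1-\prod(1-e_s)$, and $|\prod(1-e_s)|\leq\eps$ everywhere. Add this remainder to one of the products, and group them according to the index $i$.~$\Box$

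\num{approx}{\bf Lemma.} {\em Let $(U_i)$ be a finite open cover of $X$, and let $\eps>0$. Let $s_i\in\CC(U_i)$ satisfy $|s_i-s_j|\leq\eps$ on $U_i\cap U_j$. There are a tower $A'$ and an element $s\in A'$ such that $|s-s_i|\leq\eps$ above $U_i$, for every $i$.}

\dem After refining the cover, we may assume that $|s_i-a_i/g_i|\leq\eps$ and $|g_i|\geq2$ on $U_i$, with $a_i,g_i\in A$. In the disc bundle of $g_i^n$ we have $|g_i^{n-1}\xi-1/g_i|\leq2^{-n-1}$ above $U_i$. So, after passing to a tower, there are global elements $s'_i$ with $|s_i-s'_i|\leq\eps$ on $U_i$. Choose $t_i$ as in Lemma~\ref{part}, so small off $U_i$ that $|t_i|\,|s'_i-s'_j|\leq\eps$ there for all $j$. Put $s=\sum t_is'_i$. Above $U_j$, every term of $s-s'_j=\sum_it_i(s'_i-s'_j)$ has absolute value at most $\eps$.~$\Box$

\num{oka}{\bf Proposition.} {\em A smooth affine $A$-scheme $Y$ which admits a polynomial cocycle has a point with values in some tower over $A$.}

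\dem The scheme $Y$ is a retract of a standard smooth $A$-scheme (\cite{El}, \cite[Tag 07CH]{St}). So we may assume that $Y\subset\Aff^n_A$ is defined by a system $\Phi=(\Phi_1,\dots,\Phi_r)$, and that there is a polynomial matrix $G$ with $d\Phi\cdot G\equiv1$ modulo $(\Phi)$.

\snum{oka1} {\em Approximate solutions.} Let $(W_v,y_\tau)$ be the cocycle. Lift each $y_\tau$ to an $n$-tuple of polynomials in the $T_v$, $v\in\tau$. Choose open covers $(W'_v)$ and $(W''_v)$ with $\overline{W''_v}\subset W'_v$ and $\overline{W'_v}\subset W_v$. The equations of $Y$ and the compatibility with faces are expressed by finitely many polynomial identities. Their coefficients lie in the rings $\CC(W_\tau)$, so they are bounded on the sets $W'_\tau$.

Given $\eps>0$, take a tower and elements $t_v$ as in Lemma~\ref{part} for the cover $(W''_v)$. The open sets
$$O_\tau=W'_\tau-\bigcup_{v\notin\tau}\overline{W''_v}$$
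cover $X$. Above $O_\tau$ we have $|t_v|\leq\eps$ for $v\notin\tau$. Hence there is a constant $C$, {\em independent of $\eps$}, such that
$$|y_\tau(t)|\leq C\quad\text{and}\quad|\Phi(y_\tau(t))|\leq C\eps\quad\text{above }O_\tau,$$
and such that $|y_\tau(t)-y_{\tau'}(t)|\leq C\eps$ above $O_\tau\cap O_{\tau'}$. For the last inequality, compare both terms with $y_{\tau\cap\tau'}(t)$. Now apply Lemma~\ref{approx} to each coordinate, and enlarge $C$. For every small $\eps$, we get a tower $A'=R'[1/\varpi]$ and $y\in A'^n$ with $|y|\leq C$ and $|\Phi(y)|\leq C\eps$ on $X'$.

\snum{oka2} {\em Exact solutions.} Consider the system $\varpi^{-c}\Phi(y+\varpi^cG(y)w)=0$ in $r$ unknowns $w$. Choose $c$ large in terms of $C$, and then choose $\eps$ small. The system takes the form $w+\Psi(w)=0$, where all coefficients of $\Psi$ have absolute value less than $1$ on $X'$. By (\ref{spec}), these coefficients generate a finite $R'$-subalgebra of $A'$, in which they are nilpotent modulo $\varpi$. This subalgebra is henselian along $\varpi$, so the system has a solution.~$\Box$

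\section{Descent along a disc bundle}\label{DESC}

\num{desc}{\bf Proposition.} {\em Let $f\in A$ and $\alpha\in\HH^{q+1}(A)$. If $\alpha$ is Zariski-locally trivial on $\Spec A_{[f]}$, then it is Zariski-locally trivial on $\Spec A$.}

\dem There are several steps.

\snum{desc1} {\em Reduction to the excellent case.} Let $R_1$ be a finitely generated ring mapping to $R$ and containing an element $\varpi$ above the given one. The map $R_1[1/\varpi]\to A$ factors through a smooth algebra $S$ over $\ZZ[1/p]$ or $\FF_p$. Multiply generators of $S$ by a large power of $\varpi$, and adjoin them to the image of $R_1$. This gives a finitely generated subring $R_2\subset S$ which maps to $R$ and satisfies $R_2[1/\varpi]=S$.

So $R$ is a filtered colimit of the henselizations of such rings $R_2$, and we may assume that a power of $p$ lies in $\varpi R_2$. These henselizations are excellent and admissible. The formation of $A_{[f]}$ commutes with the colimit, and Zariski-local triviality descends to a finite stage. We may therefore assume that $R$ is excellent and $A$ is regular. It now suffices to show that $\alpha$ vanishes over the residue field $F$ of each generic point of $\Spec A$.

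\snum{desc2} {\em The geometry of the disc bundle.} The affine quadric $\xi\xi'=t(1-t)$ is the complement of the diagonal in $\PP^1\times\PP^1$. The map $[t:\xi]=[\xi':1-t]$ makes it a Zariski-locally trivial $\Aff^1$-bundle over $\PP^1$. Let $\mathscr X\subset\PP^1_R$ be the schematic closure of the graph of $f$, and let $J\subset\mathscr X\times\PP^1$ be the restriction of this bundle to $\mathscr X$. The scheme $J$ is affine and has no $\varpi$-torsion, so its ring is $R[\xi,f\xi,f(1-f\xi)]$. Thus $J^h=\Spec R_{[f]}$ is its henselization along $\varpi$.

For a finite extension $F'$ of $F$, put $J^h_{F'}=J^h\times_{\mathscr X}\Spec F'$. We claim that
$$\HH^i(F')\simeq\HH^i(J^h_{F'}).\leqno(*)$$
Let $\mathscr G$ be the derived direct image of $\mu_\ell^{\otimes q}$ under $\Spec F'\to\mathscr X$. Henselian base change and the acyclicity of affine bundles give
$$\HH^i(\mathscr X,\mathscr G)=\HH^i(\mathscr X/\varpi,\mathscr G)=\HH^i(J/\varpi,\mathscr G)=\HH^i(J^h,\mathscr G).$$
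The first group is $\HH^i(F')$. The last is $\HH^i(J^h_{F'})$, by smooth base change. This proves $(*)$.

\snum{desc3} {\em Reduction to first Chern classes.} There is an affine \'etale morphism $C\to J$, which is an isomorphism modulo $\varpi$, such that $\alpha$ is Zariski-locally trivial on $C[1/\varpi]$. On the smooth curve $C_F$, the class $\alpha$ is therefore a sum of Gysin images of classes at closed points. After a finite purely inseparable extension $F_1/F$, which changes no cohomology group, these points have separable residue fields. On $C_{F_1}$, the class $\alpha$ is then a sum of terms
$$\Cor_{F'/F_1}\bigl(c_1(z)\cup\beta\bigr),\qquad z\in C_F(F'),\quad\beta\in\HH^{q-1}(F',\mu_\ell^{\otimes(q-1)}).$$
By $(*)$, it suffices to prove that $c_1(z)$ vanishes in $\HH^2(J^h_{F'},\mu_\ell)$.

\snum{desc4} {\em An integral model of $z$.} Let $S$ be the normalization in $F'$ of the closure of the image of $z$ in $\mathscr X\times\PP^1$. It is finite over $(\PP^1\times\PP^1)_R$, so coherent cohomology on $S$ vanishes above degree $2$. Moreover $S[1/\varpi]$ is finite over $\PP^1_A$. So the finite $R$-module $\HH^2(S,\OO_S)$ is killed by $\varpi^c$ for some $c$.

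Write $J_S$, $C_S$ and $J^h_S$ for the base changes along $S\to\mathscr X$. The tautological section of $S\times\PP^1$ cuts out a Cartier divisor on $J_S$, isomorphic to an open subscheme of $S$. Its inverse image in $C_S$ is \'etale over $S$, hence normal. The closure of $z$ is a connected component of this inverse image, so it is a Cartier divisor on $C_S$. Let $\mathscr L$ be its line bundle.

Put $S_n=S/\varpi^n$. We have $C_S/\varpi=J_S/\varpi$, which is an $\Aff^1$-bundle over $S_1$. On a noetherian scheme where $p$ is nilpotent, $\Pic[1/p]$ is the Picard group of the perfection \cite[Lemma~3.5]{BS}. Perfect rings are reduced and seminormal, so adjoining a variable changes neither their units nor their Picard groups. Hence some power $\mathscr L^{p^a}$ is, modulo $\varpi$, the pull-back of a line bundle $\mathscr M$ on $S_1$.

\snum{desc5} {\em After increasing $a$, the bundle $\mathscr M$ lifts to $S$.} The kernel of $\OO^\times_{S_{2c+1}}\to\OO^\times_{S_1}$ is killed by a power of $p$. So we may assume that $\mathscr M$ lifts to $S_{2c+1}$.

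Suppose that $\mathscr M_n$ is a lift to $S_n$, with $n>2c$. The obstruction to extending $\mathscr M_n|_{S_{n-c}}$ to $S_{n+1}$ lies in the image of
$$\HH^2(S,\varpi^n\OO_S/\varpi^{n+1}\OO_S)\longrightarrow\HH^2(S,\varpi^{n-c}\OO_S/\varpi^{n+1}\OO_S).$$
This map is zero. Indeed its source is a quotient of $\HH^2(S,\varpi^n\OO_S)$, which maps to zero in $\HH^2(S,\varpi^{n-c}\OO_S)$. So there is $\mathscr M_{n+1}$ agreeing with $\mathscr M_n$ on $S_{n-c}$.

In the limit we obtain a formal line bundle. By Grothendieck's existence theorem, it comes from $S\otimes_R\widehat R$. By Popescu's theorem, it is then defined over a smooth $R$-algebra $R_3$ mapping to $\widehat R$. The induced map $R_3\to R/\varpi$ lifts to $R$, because $R$ is henselian. This gives the required lift $\widetilde{\mathscr M}$.

\snum{desc6} The line bundle $\mathscr L^{p^a}\otimes\widetilde{\mathscr M}^{-1}$ on $J^h_S$ is trivial modulo $\varpi$. Since $J^h_S$ is proper over $J^h$, its class in $\HH^2(J^h_S,\mu_\ell)$ vanishes by henselian base change. Restricting to the generic point of $S$ gives $p^ac_1(z)=0$ on $J^h_{F'}$. As $p\neq\ell$, the proof is complete.~$\Box$

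\section{The comparison theorem and the Hasse principle}\label{COMP}

\num{main}{\bf Theorem.} {\em Let $(R,\varpi)$ be an admissible pair whose spectrum $X$ has covering dimension at most $b$, and put $A=R[1/\varpi]$. A class $\alpha\in\HH^{q+1}(A,\mu_\ell^{\otimes q})$ which vanishes over $\hres(x)$ for every $x\in X$ is Zariski-locally trivial on $\Spec A$.}

\dem By Propositions~\ref{split} and~\ref{oka}, the class $\alpha$ is Zariski-locally trivial over some tower. Apply Proposition~\ref{desc} to each step of the tower, starting from the top.~$\Box$

\subsection*{Discrete valuations}

\num{hasse}{\bf Theorem.} {\em Let $R$ be an excellent domain of characteristic $p$, henselian along a non-zero ideal, with fraction field $F$. Let $n$ be prime to $p$, and assume that $\dim R\leq 1+b(\ell,q)$ for every prime $\ell$ dividing $n$. Let $\alpha\in\HH^{q+1}(F,\mu_n^{\otimes q})$ vanish over the completion $F_v$ for every discrete valuation $v$ of $F$ that is non-negative on $R$. Then $\alpha=0$.}

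\dem By the norm residue theorem, for any field of characteristic $p$, the group $\HH^{q+1}(-,\mu_\ell^{\otimes q})$ is the $\ell$-torsion subgroup of $\HH^{q+1}(-,\mu_n^{\otimes q})$. So we may assume $n=\ell$. Choose $\varpi\neq0$ in the given ideal such that $A=R[1/\varpi]$ is regular and $\alpha$ comes from $\HH^{q+1}(A)$. The pair $(R,\varpi)$ is admissible, and $\dim X\leq b$ by Lemma~\ref{dim}. By Theorem~\ref{main}, it suffices to show that $\alpha$ vanishes over $\hres(x)$ for every $x\in X$.

\snum{hasse1} Suppose that $x$ has a non-zero kernel $\mathfrak p\subset A$. The order function of the regular local ring $A_{\mathfrak p}$ is a discrete valuation, whose residue field is purely transcendental over $\kappa(\mathfrak p)$. By hypothesis $\alpha$ vanishes over that residue field. So it vanishes over $\kappa(\mathfrak p)$, and hence over $\hres(x)$.

\snum{hasse2} Suppose that $x$ is a valuation of $F$. We use Gabber's prime-to-$\ell$ uniformization theorem \cite[Exp.~IX, 1.1 and Exp.~II, 3.2.1]{ILO}. It provides an integral scheme $Z$, proper over $R$ and generically finite of degree prime to $\ell$, with the following property. Locally for the Nisnevich topology, $Z\to\Spec R$ factors through a regular connected scheme $Z'$, dominant and generically finite over $R$, on which $\varpi$ cuts out set-theoretically a strict normal crossings divisor.

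Some extension $w$ of $x$ to the function field of $Z$ has henselization of degree prime to $\ell$ over that of $x$. It suffices to show that $\alpha$ vanishes over this henselization. Its valuation ring maps to one of the schemes $Z'$. So it receives a local homomorphism from a henselized local ring $B$ of $Z'$.

Let $\kappa$ be the residue field of $B$. Let $t_1,\dots,t_d$ be regular parameters with $V(\varpi)=V(t_1\cdots t_r)$. By purity, the cohomology of $B[1/\varpi]$ is free over that of $\kappa$, with all twists allowed, on the products of distinct classes $(t_i)$ with $i\leq r$. The order valuation of $B$ has uniformizer $t_1$ and residue field $\kappa(t_2/t_1,\dots,t_d/t_1)$. So these products remain independent over the completion at that valuation. This completion contains one of the fields $F_v$. Hence $\alpha$ vanishes on $B[1/\varpi]$, which suffices.~$\Box$

\medskip
The next statement is the analogue, for affinoid spaces, of the injectivity in \cite[Th.~6.4]{Du}. We write $\mathscr H^{q+1}$ for the Zariski sheaf associated with $\HH^{q+1}(-,\mu_n^{\otimes q})$.

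\num{unram}{\bf Corollary.} {\em Let $R$ be an excellent ring of characteristic $p$, henselian along $\varpi R$, whose dimension satisfies the bound of Theorem~\ref{hasse}. Let $\alpha$ be a section of $\mathscr H^{q+1}$ on $\Spec R[1/\varpi]$ which vanishes over $\hres(x)$ for every point $x$ of the spectrum of $(R,\varpi)$. Then $\alpha$ vanishes over every residue field of $R[1/\varpi]$. If $R[1/\varpi]$ is regular, then $\alpha=0$.}

\dem Let $\mathfrak p$ be a prime not containing $\varpi$. By noetherian induction, we may assume that $\alpha$ vanishes at all larger primes not containing $\varpi$. Let $v$ be a discrete valuation of $\kappa(\mathfrak p)$ that is non-negative on $R/\mathfrak p$. If $v(\varpi)>0$, it defines a point of the spectrum. Otherwise its centre is one of the larger primes. In both cases $\alpha$ vanishes over the completion at $v$. Now apply Theorem~\ref{hasse} to $R/\mathfrak p$.~$\Box$

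\num{norms}{\bf Example.} Let $R$ be an excellent henselian local domain of characteristic $p$ and dimension between $1$ and $4$, with fraction field $F$. Let $D$ be a central simple $F$-algebra of squarefree index prime to $p$. By \cite[Th.~12.2]{MS}, an element $a\in F^\times$ is a reduced norm from $D$ if and only if $(a)\cup[D]=0$. Theorem~\ref{hasse} with $q=2$ therefore shows that $a$ is a reduced norm as soon as it is one over every $F_v$.

\section{Example: products with a Tate curve}\label{TATE}

\num{D} Put $\kappa=\overline{\FF}_p((z_1))\cdots((z_r))$ with $r=\ell^{q-1}$. For $0\leq j<q$, consider the form
$$\Phi_j=X_0^\ell+z_1X_1^\ell+\dots+z_{\ell^j}X_{\ell^j}^\ell.$$
Over an extension of $\kappa$ of degree prime to $\ell$, its coefficients have values that are distinct modulo $\ell$. So it has no non-trivial zero there. Let
$$D=\prod_j\bigl(\PP^{\ell^j}_\kappa-V(\Phi_j)\bigr),$$
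a smooth affine variety of dimension $b$. The $\Phi_j$ define a morphism $D\to\bU$, and we still write $u\in\HH^{q,q}(D)$ for the pull-back of $u$.

All closed points of $\bP_\kappa-D$ have degree divisible by $\ell$. So the degree modulo $\ell$ is well defined on $\mathrm{CH}^b(D)/\ell=\HH^{2b,b}(D)$. By Lemma~\ref{moore}, the class $Q(u)$ has degree $\pm1$. In particular $Q(u)\neq0$.

\num{E} Let $O=\kappa[[\varpi]]$, and let $\mathscr E$ be the minimal regular model over $O$ of the Tate curve with parameter $\varpi^3$. Its special fibre is a triangle of projective lines. Let $\omega\in\HH^1(\mathscr E,\ZZ/\ell)$ be the class whose restriction to the special fibre comes from a generator of the first cohomology group of the dual graph.

Remove from $\mathscr E$ three sections, one through each line. The result $\mathscr E^\circ$ is affine, and its special fibre is a triangle of affine lines. Let $B$ be the ring of $\mathscr E^\circ\times_\kappa D$, and let $R'$ be its $\varpi$-adic completion. This is a regular domain, and $R'[1/\varpi]$ is a smooth affinoid algebra of dimension $b+1$ over $\kappa((\varpi))$. We put
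$$\alpha=\omega\cup u\in\HH^{q+1}(B).$$

Let $y_1,\dots,y_s$ generate the $O$-algebra $B$, and put $R_0=O[\varpi y_1,\dots,\varpi y_s]\subset B$. The maximal ideal $(\varpi,\varpi y_1,\dots,\varpi y_s)$ of $R_0$ maps into $\varpi R'$. So the henselization of $R_0$ at this ideal maps to $R'$. Let $R$ be its image. It is an excellent henselian local domain of dimension at most $b+2$. Since $R_0[1/\varpi]=B[1/\varpi]$, the class $\alpha$ is defined on $R[1/\varpi]$.

\num{sharp}{\bf Theorem.} {\em
\begin{itemize}
\item[$i)$] The class $\alpha$ vanishes at every point of the Berkovich spectrum of $R'[1/\varpi]$, and is non-zero over the fraction field of $R'$.
\item[$ii)$] The ring $R$ has dimension $b+2$. The class $\alpha$ is non-zero over its fraction field $F$, and vanishes over $F_v$ for every discrete valuation $v$ of $F$ that is non-negative on $R$.
\end{itemize}}

\dem We first treat the Berkovich points, then the non-vanishing, then the remaining valuations.

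\snum{sharp1} Consider a point of $\mathscr E$ with values in a complete valued extension of $\kappa((\varpi))$. By properness, it extends to the valuation ring. The class $\omega$ is trivial on each line of the special fibre, so it vanishes on this henselian ring. Hence $\alpha$ vanishes at every point of the spectra of $(R',\varpi)$ and $(R,\varpi)$.

\snum{sharp2} Suppose that $\alpha$ vanishes over the fraction field of the regular ring $R'$. Then it comes from a class $\eta\in\HH^{q+1,q}(R')$.

Consider the diagram formed by the three components of $\Spec R'/\varpi$ and their three intersections. Each of these six schemes is $\Aff^1$-equivalent to $D$ by projection, and the indexing category has the homotopy type of a circle. So the cohomology of the homotopy colimit of the diagram is that of $S^1\times D$. Restriction to it gives maps
$$\rho:\HH^{i,j}(R')\longrightarrow\HH^{i-1,j}(D).$$
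They commute up to sign with stable operations, and they are compatible with the analogous maps in \'etale cohomology.

By the definition of $\omega$, the \'etale map sends $\alpha$ to $\pm u$. Since $\HH^{q,q}(D)=\HH^q(D)$, we get $\rho(\eta)=\pm u$. But $Q(\eta)$ lies in $\HH^{2b+1,b}(R')=0$, so $Q(u)=0$. This contradicts (\ref{D}). We have proved $i)$, and also that $\alpha$ is non-zero over $F$.

\snum{sharp3} Let $v$ be a discrete valuation of $F$ that is non-negative on $R$. If $v(\varpi)>0$, then $\alpha$ vanishes over $F_v$ by (\ref{sharp1}). Otherwise the centre of $v$ is a non-zero prime $\mathfrak p$ not containing $\varpi$, and $\dim R/\mathfrak p\leq b+1$. By (\ref{sharp1}) and Corollary~\ref{unram} applied to $R/\mathfrak p$, the class $\alpha$ vanishes over $\kappa(\mathfrak p)$. Hence it vanishes over $F_v$. Finally, Theorem~\ref{hasse} forces $\dim R=b+2$.~$\Box$

\end{document}
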